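\documentclass[12pt]{amsart}

\usepackage{amssymb,amsthm,amsmath}
\usepackage[left=2.6cm,right=2.6cm,top=3cm,bottom=3cm]{geometry}

\DeclareMathOperator{\aut}{Aut}
\DeclareMathOperator{\cay}{Cay}
\DeclareMathOperator{\iso}{Iso}
\DeclareMathOperator{\orb}{Orb}
\DeclareMathOperator{\sym}{Sym}
\newcommand{\A}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fo}{\mathfrak{o}}
\newcommand{\ov}{\overline}

\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemm}[prop]{Lemma}

\title[$CI$-property for Schur rings]{$CI$-property for Schur rings over elementary abelian groups and their direct products}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

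\begin{abstract}
Kov\'acs and Ryabov gave a sufficient condition for a generalized wreath product of $CI$-Schur rings over a direct product of elementary abelian groups to be a $CI$-Schur ring. We show that it is not necessary and replace it by a criterion. We then prove that over $C_p^n$ no condition is needed when $p$ is large in terms of $n$: every Schur ring is a $CI$-Schur ring, and $C_p^n$ is a $DCI$-group. In the opposite direction, we construct non-$CI$ elementary abelian $p$-groups of rank $O((\log p)^{1/3})$, and we disprove the conjecture that a direct product of $DCI$-groups of coprime orders is a $DCI$-group.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a finite abelian group. We write $G$ additively and compose maps from right to left. A \emph{Schur ring}, or \emph{$S$-ring}, over $G$ is a subring $\A$ of $\Z G$ spanned by the classes of a suitable partition of $G$ (see Section~2 for the definitions). Let $\iso(\A)$ be the set of combinatorial isomorphisms from $\A$ onto $S$-rings over $G$. Following Hirasaka and Muzychuk~\cite{HM}, we call $\A$ a \emph{$CI$-$S$-ring} if $\iso(\A)=\aut(G)\aut(\A)$.

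This notion comes from the isomorphism problem for Cayley graphs. The group $G$ is a \emph{$DCI$-group} if $\cay(G,X)\cong\cay(G,Y)$ always implies $Y=\alpha(X)$ for some $\alpha\in\aut(G)$. It is a \emph{$CI$-group} if this holds whenever $X=-X$. Both properties pass to subgroups. Every abelian $DCI$-group lies in the class $\mathcal{E}_c$ of abelian groups whose Sylow subgroups are elementary abelian or cyclic of order~$4$. So the classification of abelian $DCI$-groups leads to two questions.

The first concerns the largest $n=r(p)$ such that $C_p^n$ is a $DCI$-group. It is known that $r(p)\geq 5$ \cite{CL,HM,FK} and $r(2)=5$ \cite{Now}. Upper bounds were found by Muzychuk~\cite{M}, Spiga~\cite{Sp} and Somlai~\cite{Som}. Somlai's example has rank $2p+3$, and an improvement to $2p+2$ is reported in~\cite{P}. P\'alfy asks whether $r(p)$ is bounded or grows with $p$ \cite[Problem~1]{P}. The second question is the conjecture of Kov\'acs and Muzychuk~\cite{KM} and of Dobson that a direct product of $DCI$-groups of coprime orders is a $DCI$-group (see \cite[Conjecture~1]{P}). It has been verified for $C_p^4\times C_q$ \cite{KR2}, and for $C_p^2\times C_q^2$ and $C_p^2\times C_m$ with $m$ square-free~\cite{KMPRS}. Reductions to Sylow subgroups under additional hypotheses are given in~\cite{D,WQYG}.

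A basic tool in this area is the following theorem of Kov\'acs and Ryabov \cite[Theorem~1]{KR}. They proved it for direct products of elementary abelian groups, and Ryabov~\cite{R} extended it to $\mathcal{E}_c$. Put $\aut_G(\A)=\aut(\A)\cap\aut(G)$, and let a superscript $S$ denote the induced action on a section $S$. If $\A$ is the $S$-wreath product, where $S=U/L$, and $\A_U$ and $\A_{G/L}$ are $CI$-$S$-rings, then so is $\A$, provided that
\begin{equation}\label{KR}
\aut_S(\A_S)=\aut_{G/L}(\A_{G/L})^S\aut_U(\A_U)^S.
\end{equation}
Whether Condition~\eqref{KR} is necessary was left open in~\cite{KR}. The goals of this paper are to find the exact condition and to find out when the hypotheses can be dropped altogether.

For $h\in\aut(\A_{G/L})$ and $x\in G/L$ define $h_x\in\sym(S)$ by $h_x(s)=h(x+s)-h(x)$. Let $\Sigma_S(\A)$ be the set of all $\sigma\in\aut_S(\A_S)$ for which there is $h\in\aut(\A_{G/L})$ such that $h_x\in\sigma\aut(\A_U)^S$ for all $x\in G/L$.

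\begin{theo}\label{crit}
Let $G\in\mathcal{E}_c$ and let an $S$-ring $\A$ over $G$ be the $S$-wreath product, where $S=U/L$. Suppose that $\A_U$ and $\A_{G/L}$ are $CI$-$S$-rings. Then
$$\aut_{G/L}(\A_{G/L})^S\aut_U(\A_U)^S\subseteq\Sigma_S(\A)\subseteq\aut_S(\A_S),$$
and $\A$ is a $CI$-$S$-ring if and only if the first inclusion is an equality.
\end{theo}

Condition~\eqref{KR} says that both inclusions are equalities, and it is not necessary (Proposition~\ref{notnec}). Our main result removes Condition~\eqref{KR}, the hypothesis on the factors and decomposability itself, in every rank, for all but finitely many primes.

\begin{theo}\label{main}
For every $n$ there is $p_0(n)$ such that for every prime $p\geq p_0(n)$ all $S$-rings over $C_p^n$ are $CI$-$S$-rings and $C_p^n$ is a $DCI$-group.
\end{theo}

Thus $r(p)\to\infty$, which answers P\'alfy's question. However, $r(p)$ is far smaller than the known linear bounds.

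\begin{theo}\label{upper}
If $p\geq127$ is a prime and $n\geq 13\lceil(\log_2p)^{1/3}\rceil+13$, then $C_p^n$ is not a $CI$-group.
\end{theo}

Finally, the conjecture on coprime products is false.

\begin{theo}\label{coprime}
Let $q_1,\ldots,q_5$ be odd primes, not necessarily distinct.

$(1)$ The group $C_2^3\times C_{q_1}\times C_{q_2}\times C_{q_3}$ is not a $DCI$-group. It is not a $CI$-group if all $q_i\equiv1\pmod 4$.

$(2)$ The group $C_3^5\times C_{q_1}\times\cdots\times C_{q_5}$ is not a $CI$-group if all $q_i\equiv 1\pmod 3$.
\end{theo}

So $C_2^3\times C_3^3$ is a counterexample, and $C_3^5\times C_7^5$ is one of odd order. Our proof of Theorem~\ref{main} gives no explicit value of $p_0(n)$, and we do not determine the order of growth of $r(p)$. We also do not know whether Theorem~\ref{main} extends to direct products in which all the primes are large.

Section~2 contains the background, and Theorem~\ref{crit} is proved in Section~3. In Section~4 we linearize certain isomorphisms of Cayley graphs by lifting them to the $p$-adic integers. Theorem~\ref{main} is deduced in Section~5, and Theorems~\ref{upper} and~\ref{coprime} are proved in Section~6.

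\section{Preliminaries}

Throughout, $\Z_p$ and $\Q_p$ are the $p$-adic integers and the $p$-adic numbers, and a bar denotes reduction modulo $p$. The standard basis vectors are $e_1,e_2,\ldots$, and $x_{<l}=(x_1,\ldots,x_{l-1})$.

\subsection{$S$-rings and their isomorphisms}

A subring $\A\subseteq\Z G$ is an \emph{$S$-ring} if it is spanned by the class sums of a partition of $G$ which has $\{0\}$ as a class and is invariant under $x\mapsto-x$. The classes are the \emph{basic sets} of $\A$. For example, the orbits of a subgroup of $\aut(G)$ are the basic sets of an $S$-ring, which is called \emph{cyclotomic}. If subgroups $L\leq U$ are unions of basic sets, then the images in $S=U/L$ of the basic sets inside $U$ define an $S$-ring $\A_S$. If also every basic set outside $U$ is a union of $L$-cosets, then $\A$ is the \emph{$S$-wreath product}; it is \emph{decomposable} if this holds with $L\neq0$ and $U\neq G$. Any two $S$-rings over $U$ and $G/L$ that induce the same $S$-ring over $S$ arise from a unique $S$-wreath product \cite[Theorem~3.4]{EP}.

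For $X\subseteq G$ let $R(X)=\{(x,y):y-x\in X\}$ be the arc set of $\cay(G,X)$. A permutation $f$ of $G$ lies in $\iso(\A)$ if for each basic set $X$ there is a set $X^f$ with $f(R(X))=R(X^f)$. The sets $X^f$ are then the basic sets of an $S$-ring. The map $X\mapsto X^f$ extends to unions of basic sets, and takes subgroups to subgroups of the same order. The group $\aut(\A)$ consists of those $f$ for which $X^f=X$ for all $X$. So $\A$ is a $CI$-$S$-ring if and only if for every $f\in\iso(\A)$ there is $\alpha\in\aut(G)$ with $\alpha(X)=X^f$ for all basic sets $X$.

Let $T$ be the group of translations of $G$. The \emph{orbitals} of $K\leq\sym(G)$ are its orbits on $G\times G$, and $K$ is \emph{$2$-closed} if it contains every permutation that preserves each of them. The next lemma is a form of Babai's criterion~\cite{B}.

\begin{lemm}\label{babai}
Suppose that in every $2$-closed group $K$ with $T\leq K\leq\sym(G)$ all regular subgroups isomorphic to $G$ are conjugate. Then all $S$-rings over $G$ are $CI$-$S$-rings, and $G$ is a $DCI$-group.
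\end{lemm}

\begin{proof}
Let $f$ map each member of a family of relations $R(X)$ to a relation of the same form, and let $K$ be the group preserving each member. Then $f^{-1}Tf\leq K$. So $fk$ normalizes $T$ for some $k\in K$, and $f\in\aut(G)TK=\aut(G)K$.
\end{proof}

We also need Schur's argument on multipliers (cf.\ \cite[Theorem~23.9]{Wi}).

\begin{lemm}\label{mult}
If a permutation $f$ of $\F_p^n$ maps $R(X)$ onto $R(Y)$, then it maps $R(tX)$ onto $R(tY)$ for every $t\in\F_p^*$.
\end{lemm}

\begin{proof}
It suffices to consider a prime $t\neq p$. The adjacency matrix of $R(X)$ is a sum of commuting permutation matrices, so its $t$th power is congruent modulo $t$ to the adjacency matrix of $R(tX)$. The same holds for $Y$.
\end{proof}

\subsection{Unitriangular maps}

A map $g=(g_1,\ldots,g_n)$ is \emph{unitriangular} if $g_l(x)-x_l$ depends only on $x_{<l}$ for every $l$. The unitriangular permutations of $G=\F_p^n$ form a $p$-group $W$. Put $W_0=W\cap\aut(G)$.

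\begin{lemm}\label{sylow}
$(1)$ A $p$-subgroup of $\sym(G)$ containing $T$ lies in $W$ after a change of basis.

$(2)$ Every regular elementary abelian subgroup $T'\leq W$ is conjugate to $T$ in $W$.
\end{lemm}

\begin{proof}
A transitive $p$-group has a chain of block systems with successive ratios $p$. If it contains $T$, the blocks are the cosets of the subspaces in a complete flag. The stabilizer of a block induces on its $p$ sub-blocks a group of order $p$, which must be the group induced by translations. This gives~$(1)$.

Choose $t_l\in T'$ with $t_l(0)=e_l$. Since $T'$ is abelian and transitive, $t_l$ fixes the first $l-1$ coordinates of every point. Hence $\varphi(x)=t_1^{x_1}\cdots t_n^{x_n}(0)$ is unitriangular, and $\varphi T\varphi^{-1}=T'$.
\end{proof}

A \emph{triangular system} is a set of polynomials $\Phi_l=x_l-\varphi_l(x_{<l})$, where $l$ runs over some subset of $\{1,\ldots,n\}$. If their degrees are at most $d$, their zero set is a \emph{triangular set of degree at most $d$}. It is parametrized polynomially by the remaining coordinates. The next lemma is a finite version of the Chevalley--Rosenlicht description of unipotent orbits.

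\begin{lemm}\label{orbits}
There is $d(n)$ such that for $p\geq n$ every orbit of every $H\leq W_0$ is a triangular set of degree at most $d(n)$.
\end{lemm}

\begin{proof}
Fix $v\in G$ and put $H_l=\{h\in H:(hv)_{<l}=v_{<l}\}$. The map $h\mapsto(hv)_l-v_l$ is a homomorphism $H_l\to\F_p$ with kernel $H_{l+1}$. Let $J$ be the set of $l$ for which it is nonzero, and for $l\in J$ let $h_l\in H_l$ have image $1$. Then $Hv$ consists of the vectors $w=(\prod_{l\in J}h_l^{t_l})v$, with the factors in increasing order. As $h^t=\sum_{j<n}\binom tj(h-1)^j$, the coordinates of $w$ are polynomials of degree less than $n^2$ in the $t_l$. Moreover, $w_l-t_l$ for $l\in J$, and $w_l$ for $l\notin J$, depend only on the $t_j$ with $j<l$. Solve successively for the $t_l$ and substitute the results into the $w_l$ with $l\notin J$.
\end{proof}

Let $C$ be a commutative ring. A \emph{triangular field} over $C$ is a tuple $Z$ with $Z_l\in C[x_{<l}]$. We identify it with the derivation $\sum_lZ_l\,\partial/\partial x_l$.

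\begin{lemm}\label{poly}
Let $d\geq1$ and $D=(d+1)^n$, and let $D!$ be invertible in $C$. For polynomial maps over $C$ in at most $n$ variables the following hold.

$(1)$ The unitriangular maps of degree at most $d$ generate a group whose elements have degree at most $D$.

$(2)$ For $g$ in this group, $g^t$ $(t=0,1,\ldots)$ is a polynomial in $t$ of degree at most $D$. The coefficient of $t$ is a triangular field, denoted by $\log g$. If $pC=0$, then $g^p=1$.

$(3)$ If $Z$ is a triangular field of degree at most $d$, then $Z^jx_l=0$ for $j>D$, and $\exp Z=(\sum_{j\leq D}Z^jx_l/j!)_l$ is a unitriangular map of degree at most $D$.
\end{lemm}

\begin{proof}
Give $x_l$ the weight $(d+1)^l$. The maps $g$ for which each $g_l-x_l$ has smaller weight than $x_l$ form a group containing the maps in~$(1)$. For such $g$ the operator $\nu:f\mapsto f\circ g-f$ lowers weights, and $(g^t)_l=\sum_{j\leq D}\binom tj\nu^jx_l$. The derivation $Z$ also lowers weights.
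\end{proof}

Note that if $g_{<l}=x_{<l}$, then $(\log g)_{<l}=0$ and $(\log g)_l=g_l-x_l$. Likewise, if $Z_{<l}=0$, then $(\exp Z)_{<l}=x_{<l}$ and $(\exp Z)_l=x_l+Z_l$.

\subsection{Finitely generated rings}

We use two standard facts. \emph{Generic freeness} \cite[Theorem~14.4]{E}: if $\fo$ is a noetherian domain and $Q$ is a finitely generated $\fo[z_1,\ldots,z_n]$-module, then $Q[1/c]$ is free over $\fo[1/c]$ for some $0\neq c\in\fo$. The \emph{Artin--Rees lemma} \cite[Lemma~5.1]{E}: if $Q'\subseteq Q$ are finitely generated modules over a noetherian ring with an ideal $\fa$, then there is $c$ such that $\fa^{e+c}Q\cap Q'\subseteq\fa^eQ'$ for all $e\geq0$. The next lemma is a variant of Cassels' embedding theorem~\cite{C}.

\begin{lemm}\label{embed}
Let $\fo$ be a finitely generated domain of characteristic $0$. There is $0\neq c\in\fo$ such that every homomorphism $\rho:\fo\to\F_p$ with $\rho(c)\neq0$ lifts to an embedding $\fo\to\Z_p$.
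\end{lemm}

\begin{proof}
Choose in $\fo$ a transcendence basis $t=(t_1,\ldots,t_s)$ over $\Q$, an element $\theta$ integral over $\Z[t]$, and $0\neq b\in\Z[t]$ such that $\fo\subseteq\Z[t,\theta,1/b]$. Let $\chi$ be the minimal polynomial of $\theta$ over $\Z[t]$, and put $c=b\chi'(\theta)$. As the residue classes in $\Z_p$ are uncountable, the $\rho(t_j)$ have algebraically independent lifts. By Hensel's lemma $\rho(\theta)$ then lifts to a root of $\chi$. Since $b$ is sent to a unit, this defines a lift of $\rho$. It is injective on $\Z[t]$, and hence on the domain $\fo$, which is algebraic over $\Z[t]$.
\end{proof}

\section{Proof of Theorem~\ref{crit}}

We use three properties of a group $G\in\mathcal{E}_c$ with subgroups $L\leq U$.

(a) Every pair $L'\leq U'$ with $|L'|=|L|$ and $|U'|=|U|$ is the image of $L\leq U$ under an automorphism of $G$.

(b) Every automorphism of $S$ is induced by an automorphism of $U$ preserving $L$.

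(c) If $\varphi\in\aut(U)$ preserves $L$, $\psi\in\aut(G/L)$ preserves $S$, and $\varphi^S=\psi^S$, then some $\alpha\in\aut(G)$ induces both $\varphi$ and $\psi$.

Each can be checked on the Sylow subgroups, where (a) and (b) are clear. Property (c) is the gluing step of \cite{KR,R}. In a vector space, extend $\varphi$ by sending each vector $x$ in a basis of a complement to $U$ to any element of $\psi(x+L)$. In $C_4$, take $\varphi$ if $U=C_4$, take $\psi$ if $L=0$, and take the identity otherwise.

If $\beta\in\aut_{G/L}(\A_{G/L})$ and $\gamma\in\aut_U(\A_U)$, then the choice $h=\beta$ shows that $\beta^S\gamma^S\in\Sigma_S(\A)$. This proves the first inclusion. The second holds by definition.

Suppose that the first inclusion is an equality, and let $f\in\iso(\A)$. We may replace $f$ by any element of $\aut(G)f$. By (a), we may assume that $U^f=U$ and $L^f=L$. Since $\A_{G/L}$ is a $CI$-$S$-ring, $f^{G/L}=\psi h$ with $\psi\in\aut(G/L)$ and $h\in\aut(\A_{G/L})$. Here $\psi$ preserves $S$, so it lifts to $G$ by (b) and (c). Thus we may assume that $f^{G/L}=h$. Then $X^f=X$ for every basic set $X$ outside $U$.

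Since $\A_U$ is a $CI$-$S$-ring, there is $\varphi\in\aut(U)$ with $X^f=\varphi(X)$ for all basic sets $X\subseteq U$. For every $x\in G$ the permutation $u\mapsto f(x+u)-f(x)$ of $U$ then lies in $\varphi\aut(\A_U)$, and it induces $h_{x+L}\in\aut(\A_S)$. Hence $\varphi^S\in\Sigma_S(\A)$, and so $\varphi^S=\beta^S\gamma^S$ with $\beta$ and $\gamma$ as above. By (c), some $\alpha\in\aut(G)$ induces $\varphi\gamma^{-1}$ and $\beta$. Then $\alpha(X)=X^f$ for all basic sets $X$. So $\A$ is a $CI$-$S$-ring.

Conversely, let $\A$ be a $CI$-$S$-ring, let $\sigma\in\Sigma_S(\A)$, and let $h$ be as in the definition of $\Sigma_S(\A)$. By (b), $\sigma=\varphi^S$ for some $\varphi\in\aut(U)$. We build a permutation coset by coset, as in the generalized wreath product of permutation groups~\cite{EP}. For each $x$ in a transversal of $U$ in $G$, choose $x'\in h(x+L)$ and $k_x\in\aut(\A_U)$ with $h_{x+L}=\sigma k_x^S$. Put
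$$f(x+u)=x'+\varphi(k_x(u)),\qquad u\in U.$$
Then $f$ is a permutation of $G$ inducing $h$. For a basic set $X$ it maps $R(X)$ onto $R(\varphi(X))$ if $X\subseteq U$, and onto itself otherwise. So $f\in\iso(\A)$, and some $\alpha\in\aut(G)$ acts on the basic sets as $f$ does. It follows that $\alpha^{G/L}\in\aut_{G/L}(\A_{G/L})$ and $\gamma=(\alpha^U)^{-1}\varphi\in\aut_U(\A_U)$. Since $\sigma=(\alpha^{G/L})^S\gamma^S$, the theorem is proved.

\section{Linearization of unitriangular isomorphisms}

This section is devoted to the following statement.

\begin{prop}\label{linear}
Fix $n,m,d$, and let $p$ be a sufficiently large prime. Let $X^{(1)}_k,X^{(2)}_k\subseteq\F_p^n$, $1\leq k\leq m$, be triangular sets of degree at most $d$. If some $g\in W$ maps $R(X_k^{(1)})$ onto $R(X_k^{(2)})$ for all $k$, then some $A\in W_0$ maps $X_k^{(1)}$ onto $X_k^{(2)}$ for all $k$.
\end{prop}

If the degree of $g$ is small compared with $p$, one can take for $A$ its derivative at $0$. The main task is therefore to lower the degree of $g$. We do this with $p$-adic automorphisms, which in the intermediate steps need not act on $\F_p^n$.

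\subsection{Lifting to characteristic zero}

Assume that the proposition fails for infinitely many primes. Fix a counterexample for each of them, and a nonprincipal ultrafilter on the set of these primes. The words ``almost all $p$'' refer to this ultrafilter.

For almost all $p$ the $2m$ triangular systems have index sets independent of $p$. Their coefficients define finitely many elements of the ultraproduct of the fields $\F_p$, which is a field of characteristic $0$. Let $\fo$ be the ring generated by these elements. It is finitely presented. So for almost all $p$ there is a homomorphism $\rho_p:\fo\to\F_p$ taking the generators to the coefficients of the counterexample for $p$. Every fixed $c\neq0$ satisfies $\rho_p(c)\neq0$ for almost all $p$. By Lemma~\ref{embed}, we may regard $\fo$ as a subring of $\Z_p$ in such a way that $\rho_p$ is reduction modulo~$p$.

We now have $2m$ triangular systems over $\fo$ that do not depend on $p$. From here on $X_k^{(1)}$ and $X_k^{(2)}$ denote their zero sets in $\Lambda=\Z_p^n$; the original sets are the reductions of these. Each of the letters $X,Y$ stands for either of the families $X^{(1)},X^{(2)}$.

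All statements in this section are made for almost all $p$. A degree is \emph{bounded} if it is at most a constant that is independent of $p$ and of the particular functions involved. A bound in a conclusion, and the set of admissible $p$, may depend on the bounds in the hypothesis. Only finitely many bounds are used in the proof, so we may assume that all of them are less than~$p$.

\subsection{Linear difference equations}

Put $\cP=\Q_p[x_1,\ldots,x_n]$ and $\cI=\{f\in\cP:f(\Lambda)\subseteq\Z_p\}$. The polynomials $\binom x\alpha=\prod_s\binom{x_s}{\alpha_s}$ form a $\Z_p$-basis of $\cI$. Their reductions form a basis of the ring $\cF$ of locally constant functions $\Lambda\to\F_p$, so $\cF=\cI/p\cI$. Let $\cI_{<i}$ and $\cF_{<i}$ be the subrings of functions of $x_{<i}$.

For $f$ in $\cP$ or $\cF$, let $\deg_if$ be the largest value of $\alpha_i+\cdots+\alpha_n$ in the expansion of $f$ in this basis. For a tuple we take the maximum over its entries. If $e<p$, then the elements of $\cI$ with $\deg_if\leq e$ are the polynomials of degree at most $e$ in $x_i,\ldots,x_n$ over $\cI_{<i}$. The same holds for $\cF$ and $\cF_{<i}$. We will apply Lemma~\ref{poly} over these two coefficient rings and over $\Q_p$.

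For $v\in\Lambda$ put $\Delta_vf(x)=f(x+v)-f(x)$, and write $\Delta_s=\Delta_{e_s}$. Let $\partial_s=\partial/\partial x_s$ and $\partial_v=\sum_sv_s\partial_s$. The ring $\Q_p[[\partial]]=\Q_p[[\Delta]]$ of power series in these operators acts on $\cP$, and its subring $\Z_p[[\Delta]]$ acts on $\cI$ and $\cF$. We have
\begin{equation}\label{unit}
\Delta_v=\prod_s(1+\Delta_s)^{v_s}-1=u_v\partial_v,\qquad\text{where } u_v=\sum_{j\geq0}\frac{\partial_v^j}{(j+1)!}.
\end{equation}
Let $B(i,e)$ be the set of multi-indices $\beta$ with $\beta_{<i}=0$ and $|\beta|=e$. Then $\deg_if<e$ if and only if $\Delta^\beta f=0$ for all $\beta\in B(i,e)$.

Suppose that for each $p$ we are given a finite system $D$ of equations $\sum_bD_{ab}Z_b=0$ with $D_{ab}\in\Z_p[[\Delta]]$. We call $D$ \emph{homogeneous} if
$$D_{ab}=u_a\,\sigma_{ab}(\partial)\,w_b,$$
where $u_a,w_b\in\Q_p[[\partial]]$ have constant term $1$, and $\sigma_{ab}\in\fo[z_1,\ldots,z_n]$ is zero or a form of degree $r_a+s_b$. Here the matrix $(\sigma_{ab})$ and the integers $r_a,s_b$ must not depend on $p$. By~\eqref{unit}, any fixed finite set of equations
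\begin{equation}\label{monomial}
\Delta_{v_1}\cdots\Delta_{v_j}\lambda(Z)=0\qquad(j\geq0),
\end{equation}
with vectors $v_1,\ldots,v_j$ and linear forms $\lambda$ over $\fo$, is homogeneous. If one unknown of $D$ is distinguished, we write $D(\cP)$, $D(\cI)$ and $D(\cF)$ for the sets of its values in the solutions over $\cP$, $\cI$ and $\cF$.

\begin{lemm}\label{lift}
Let $D$ be homogeneous. Then every solution over $\cF$ is the reduction of a solution over $\cI$. Moreover, $D(\cF)=\ov{D(\cI)}$ and $D(\cI)=\cI\cap D(\cP)$.
\end{lemm}

\begin{proof}
Grade the free $\fo[z]$-module with basis $(\epsilon_b)$ by $\deg\epsilon_b=-s_b$, and let $Q$ be its quotient by the homogeneous elements $\sum_b\sigma_{ab}\epsilon_b$. By generic freeness, $Q\otimes\Z_p$ is free over $\Z_p$. So the components of degree $e$ of $Q\otimes\Q_p$ and $Q\otimes\F_p$ have the same dimension $q_e$. Say that $Z$ has height at most $e$ if $\deg_1Z_b\leq e+s_b$ for all $b$.

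Over $\cP$, the substitution $Z_b'=w_bZ_b$ preserves heights and turns $D$ into the system $\sum_b\sigma_{ab}(\partial)Z'_b=0$. Its solution space is the graded dual of $Q\otimes\Q_p$. Hence the solutions of $D$ of height at most $e$ form a space of dimension $\sum_{j\leq e}q_j$. Those with entries in $\cI$ form a direct summand of this rank in the module of all tuples over $\cI$ of height at most $e$. So their reductions form a space of dimension $\sum_{j\leq e}q_j$.

Let $Z$ be a solution over $\cF$ of height at most $e$. The rule $\sum_b\tau_b\epsilon_b\mapsto\sum_b\tau_b(\Delta)Z_b\in\F_p$ defines a linear functional on the component of degree $e$ of the free $\F_p[z]$-module. It is zero exactly when $Z$ has height less than $e$. It factors through $Q\otimes\F_p$, because $D_{ab}-\sigma_{ab}(\Delta)$ has order greater than $r_a+s_b$. So the solutions over $\cF$ of height at most $e$ form a space of dimension at most $\sum_{j\leq e}q_j$. Therefore all of them lift, and $D(\cF)=\ov{D(\cI)}$.

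For the last equality it suffices to show that $f\in\cI$ and $pf\in D(\cI)$ imply $f\in D(\cI)$. Let $Z$ be a solution over $\cI$ with distinguished entry $Z_b=pf$. Then $\ov Z$ solves the homogeneous system obtained by adding to $D$ the equation $Z_b=0$. Lift it to a solution $Z'$ of that system. Then $(Z-Z')/p$ is a solution of $D$ over $\cI$ with distinguished entry $f$.
\end{proof}

\subsection{$p$-adic automorphisms}

A \emph{tangent pair} of $X$ is a pair $(v,\lambda)$, where $v$ is a zero of the system defining some $X_k$, and $\lambda=d\Phi(v)$ is the differential at $v$ of a polynomial $\Phi$ of that system. Choose finitely many tangent pairs over $\fo$ whose tensors $v\otimes\lambda$ span, over the field of fractions, the tensors of all tangent pairs over $\fo$. These tensors are polynomial functions of the free coordinates of $v$, and $\fo$ is infinite. So the chosen tensors also span those of all tangent pairs over $\Q_p$. Let $E_l=E_l(X)$ be the following system in $Z=(Z_1,\ldots,Z_n)$:
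$$Z_{<l}=0,\qquad\Delta_sZ_j=0\ \ (s\geq j),\qquad\Delta_v\lambda(Z)=0\ \text{ for the chosen pairs }(v,\lambda).$$
It has the form~\eqref{monomial}. Over $\cP$, the equation $\Delta_v\lambda(Z)=0$ is equivalent to $\partial_v\lambda(Z)=0$, which is linear in $v\otimes\lambda$. So a solution over $\cP$ satisfies this equation for all tangent pairs over $\Q_p$.

Distinguish the unknown $Z_l$ and put $M_l=M_l(X)=E_l(\cI)$. This module consists of functions of $x_{<l}$ and is invariant under translations. By Lemma~\ref{lift},
\begin{equation}\label{sat}
M_l=\cI\cap E_l(\cP),\qquad\ov M_l=E_l(\cF).
\end{equation}

\begin{lemm}\label{AR}
Let $i\leq l$.

$(1)$ If $\mu\in M_l$ (resp.\ $\mu\in\ov M_l$) and $\deg_i\mu$ is bounded, then $E_l$ has a solution $Z$ over $\cI$ such that $\deg_iZ$ is bounded and $Z_l=\mu$ (resp.\ $\ov Z_l=\mu$).

$(2)$ Let $f\in\cF$. If for each $s\geq i$ the coset $\Delta_sf+\ov M_l$ contains a function of bounded $\deg_i$, then so does $f+\ov M_l$.
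\end{lemm}

\begin{proof}
Put $C=\Q_p[z]$ and $\fa=(z_i,\ldots,z_n)$. The pairing $(\sigma,f)\mapsto(\sigma(\partial)f)(0)$ identifies $\cP$ with the graded dual of $C$. The solutions of $E_l$ over $\cP$ form the annihilator $N^\perp$ of a graded submodule $N\subseteq C^n$, whose generators are defined over $\fo$ and do not depend on $p$. For a graded submodule $N'\subseteq C^n$ put $J(N')=\{\sigma\in C:\sigma\epsilon_l\in N'\}$. By linear algebra in each degree, the $l$th entries of the elements of $(N')^\perp$ form $J(N')^\perp$.

Put $J=J(N)$. The Artin--Rees lemma for $C/J\subseteq C^n/N$ and for $J\subseteq C$ gives $c$ such that, for all $e$,
$$J(N+\fa^{e+c}C^n)\subseteq J+\fa^e,\qquad J\cap\fa^{e+c}\subseteq\fa^eJ.$$
We can find $c$ over the field of fractions of $\fo$ and then extend scalars, so $c$ does not depend on $p$. Passing to annihilators, we get
\begin{equation}\label{dual}
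J^\perp\cap(\fa^e)^\perp\subseteq J(N+\fa^{e+c}C^n)^\perp,\qquad(\fa^eJ)^\perp\subseteq J^\perp+(\fa^{e+c})^\perp.
\end{equation}
Here $(\fa^e)^\perp=\{f\in\cP:\deg_if<e\}$. We express each inclusion in the form $D(\cP)\subseteq D'(\cP)$ with homogeneous $D$ and $D'$. Lemma~\ref{lift} then gives $D(\cI)\subseteq D'(\cI)$ and $D(\cF)\subseteq\ov{D'(\cI)}$.

For $(1)$, obtain $D$ and $D'$ by adding to $E_l$ the conditions $\deg_iZ_l<e$ and $\deg_iZ<e+c$, respectively, and distinguish $Z_l$. Both systems have the form~\eqref{monomial}, and the first inclusion in~\eqref{dual} gives the statement.

The hypothesis of $(2)$ implies that $\Delta^\beta f\in\ov M_l$ for all $\beta\in B(i,e)$, for some bounded $e$. Let $D$ have as unknowns $f$ and tuples $Z^\beta$, $\beta\in B(i,e)$. Its equations say that $Z^\beta$ solves $E_l$ and $\Delta^\beta f=Z^\beta_l$. To see that $D$ is homogeneous, write $\Delta^\beta=u^\beta\partial^\beta$ using~\eqref{unit}. Take $(w_b,s_b)=(1,e)$ for $f$, and $(w_b,s_b)=((u^\beta)^{-1},0)$ for the entries of $Z^\beta$. Let $D'$ say that $Z$ solves $E_l$ and $\deg_i(f-Z_l)<e+c$; it has the form~\eqref{monomial}. Distinguish $f$ in both systems. Since $J^\perp$ is invariant under $\Q_p[[\partial]]$, the two sides of the second inclusion in~\eqref{dual} are $D(\cP)$ and $D'(\cP)$. This proves $(2)$.
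\end{proof}

Let $\Gamma_l=\Gamma_l(X)$ be the group of unitriangular permutations $h$ of $\Lambda$ which have coordinates in $\cI$, satisfy $h_{<l}=x_{<l}$, and preserve every relation $R(X_k)\subseteq\Lambda\times\Lambda$. It is normalized by the translations.

\begin{lemm}\label{group}
$(1)$ If $i\leq l$, $\mu\in\ov M_l$ and $\deg_i\mu$ is bounded, then there is $h\in\Gamma_l$ such that $\deg_ih$ is bounded and $\ov h_l=\ov x_l+\mu$.

$(2)$ If $h,h'\in\Gamma_1$ and $\ov h_{<l}=\ov{h'}_{<l}$, then $\ov{h'}_l-\ov h_l\in\ov M_l$.
\end{lemm}

Note that for $i=l$ Statement~$(1)$ applies to every $\mu\in\ov M_l$.

\begin{proof}
Let $Z$ solve $E_l$ over $\cP$, and fix $k$. The polynomials $\Phi(x'-x)$, with $\Phi$ in the system of $X_k$, are part of a coordinate system of $\Q_p[x,x']$. So they generate the ideal of all polynomials vanishing on their common zeros. The locally nilpotent derivation
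$$\sum_j\Bigl(Z_j(x)\frac{\partial}{\partial x_j}+Z_j(x')\frac{\partial}{\partial x'_j}\Bigr)$$
preserves this ideal, because $\Delta_v\lambda(Z)=0$ for all tangent pairs over $\Q_p$. Hence the mutually inverse maps $\exp(\pm Z)$ preserve the set of common zeros. If in addition $Z$ has entries in $\cI$ and $\deg_iZ$ is bounded for some $i\leq l$, then Lemma~\ref{poly} over $\cI_{<i}$ shows that $\exp Z\in\Gamma_l$ and that $\deg_i\exp Z$ is bounded. So $(1)$ follows from Lemma~\ref{AR}.

Next let $h\in\Gamma_j$. For $x\in\Lambda$, $v\in X_k$ and $\Phi$ as above, the polynomial $\Phi(h^t(x+v)-h^t(x))$ in $t$ vanishes at all $t=0,1,\ldots$. So its coefficient of $t$ is zero, which says that $\log h$ solves $E_j$ over $\cP$. By~\eqref{sat}, $h_j-x_j\in M_j$.

Now let $h,h'$ be as in $(2)$, and suppose that $h_{<j}=h'_{<j}$ for some $j<l$. Then $h'h^{-1}\in\Gamma_j$, and $(h'h^{-1})_j-x_j=(h'_j-h_j)\circ h^{-1}$ lies in $M_j\cap p\cI$. By~\eqref{sat} it equals $p\mu$ with $\mu\in M_j$. By Lemma~\ref{AR}, there is a solution $Z$ of $E_j$ over $\cI$ with $Z_j=\mu$ and bounded $\deg_jZ$. The element $\exp(pZ)h\in\Gamma_1$ has the same reduction as $h$ and the same first $j$ coordinates as $h'$. Doing this for $j=1,\ldots,l-1$, we may assume that $h_{<l}=h'_{<l}$. Then $h^{-1}h'\in\Gamma_l$ and $h'_l-h_l=(h^{-1}h')_l-x_l\in M_l$.
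\end{proof}

\subsection{Lowering the degree}

For $1\leq i\leq n+1$ put $\Lambda_i=\Z_p^{i-1}\times\F_p^{n-i+1}$, and let $\pi_i:\Lambda\to\Lambda_i$ be the natural map. By triangularity, $\pi_i(X_k)$ consists of the points that satisfy the equations of $X_k$ of index less than $i$ exactly and the others modulo $p$.

Let $\iso_i(X,Y)$ be the set of continuous unitriangular permutations $g$ of $\Lambda_i$ with $g_{<i}=x_{<i}$ that map $R(\pi_i(X_k))$ onto $R(\pi_i(Y_k))$ for all $k$. Such maps can be composed and inverted. For a map $F:\Lambda\to\Lambda_i$ with $F_{<i}=x_{<i}$ and $F_i,\ldots,F_n\in\cF$, the degree $\deg_i$ refers to the latter coordinates. If $\deg_iF<p$, then $F$ factors through $\pi_i$.

\begin{lemm}\label{key}
Let $1\leq i\leq n$ and $g\in\iso_i(X,Y)$.

$(A_i)$ There is $h\in\Gamma_{i+1}(X)$ such that $\deg_i(g\pi_ih)$ is bounded.

$(B_i)$ If $X=Y$, then $g\pi_i=\pi_ih$ for some $h\in\Gamma_i(X)$.
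\end{lemm}

\begin{proof}
We use downward induction on $i$, for all choices of $X$ and $Y$ at once. Statement $(B_{n+1})$ is trivial. Assume $(B_{i+1})$. In this proof a function or a map is called \emph{bounded} if its $\deg_i$ is bounded. Put
$$\cO(g)=\{g\pi_ih:h\in\Gamma_{i+1}(X)\}.$$
If $l\geq i$ and $\mu\in\ov M_l(Y)$ is bounded, then the element of $\Gamma_l(Y)$ given by Lemma~\ref{group}(1) and its inverse are polynomial maps over $\cI_{<i}$. So this element induces a bounded map $\kappa_\mu\in\iso_i(Y,Y)$, which fixes the first $l-1$ coordinates and adds $\mu$ to the $l$th.

\medskip
\emph{Step 1. If $g'\in\iso_i(X,Y)$ and $g'_i=g_i$, then $\cO(g')=\cO(g)$.}

The map $g^{-1}g'\in\iso_i(X,X)$ fixes the $i$th coordinate. Its later coordinates therefore define a permutation of $\Lambda_{i+1}$ that fixes the first $i$ coordinates and induces $g^{-1}g'$. This permutation lies in $\iso_{i+1}(X,X)$. Indeed, a vector lies in $\pi_{i+1}(X_k)$ if and only if its image lies in $\pi_i(X_k)$ and its first $i$ coordinates satisfy the equation of index $i$, if there is one. By $(B_{i+1})$, we get $g^{-1}g'\pi_i=\pi_ih$ with $h\in\Gamma_{i+1}(X)$, as required.

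\medskip
\emph{Step 2. For $F\in\cO(g)$ and $l>i$ the following hold.}

(a) $\{F'_l-F_l:F'\in\cO(g),\ F'_{<l}=F_{<l}\}=\ov M_l(X)$.

(b) The set $\cO(g)$ contains $\kappa F$ for every $\kappa\in\iso_i(Y,Y)$ fixing the $i$th coordinate. For $s\geq i$ it also contains the map $x\mapsto F(x+e_s)-\pi_i(e_s)$.

(c) If $\mu\in\ov M_l(Y)$ is bounded, then $\mu\circ F\in\ov M_l(X)$.

Write $F=g\pi_ih$ and $F'=g\pi_ih'$. If $F'_{<l}=F_{<l}$, then $\ov{h'}_{<l}=\ov h_{<l}$ and $F'_l-F_l=\ov{h'}_l-\ov h_l$. So one inclusion in (a) is Lemma~\ref{group}(2). For the other, compose $F$ on the right with the elements of $\Gamma_l(X)$ given by Lemma~\ref{group}(1). To get (b), apply Step~1 to $\kappa g$ and to the conjugate of $g$ by a translation, and recall that translations normalize $\Gamma_{i+1}(X)$. Statement (c) follows from (a) and (b) with $F'=\kappa_\mu F$.

\medskip
\emph{Step 3. Proof of $(A_i)$.}

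We show by induction on $j=i+1,\ldots,n+1$, for all $X,Y,g$ at once, that $\cO(g)$ contains a map $F$ with $F_{<j}$ bounded. For $j=i+1$ any $F$ will do. Let $j\leq n$, and choose $F\in\cO(g)$ and $F^*\in\cO(g^{-1})$ such that $\gamma=F_{<j}$ and $\gamma^*=F^*_{<j}$ are bounded. We regard $\gamma$ and $\gamma^*$ as unitriangular polynomial maps in $x_i,\ldots,x_{j-1}$ over $\cF_{<i}$. By Lemma~\ref{poly}, one constant bounds the degrees of all elements of $\langle\gamma,\gamma^*\rangle$, and $\gamma^{-1}=(\gamma^*\gamma)^{p-1}\gamma^*$.

Let $i<l<j$ and let $\mu\in\ov M_l(X)$ be bounded. Applying (c) alternately to $F^*$ and $F$, we get $\mu\circ\gamma^*\in\ov M_l(Y)$, then $\mu\circ\gamma^*\gamma\in\ov M_l(X)$, and so on. The same degree bound serves in all these applications. Therefore
\begin{equation}\label{transport}
\mu\circ\gamma^{-1}\text{ is a bounded element of }\ov M_l(Y).
\end{equation}

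Fix $s\geq i$ and put $F'(x)=F(x+e_s)-\pi_i(e_s)$. Then $F'\in\cO(g)$ by (b), and $F'_{<j}$ is bounded. We claim that for $l=i+1,\ldots,j$ there is a bounded $\kappa\in\iso_i(Y,Y)$ that fixes the $i$th coordinate and satisfies $(\kappa F')_{<l}=F_{<l}$. For $l=i+1$ take the identity. Given $\kappa$ for some $l<j$, the function $\mu=F_l-(\kappa F')_l$ is bounded, and it lies in $\ov M_l(X)$ by (a) and (b). By~\eqref{transport} we can form $\kappa_{\mu\circ\gamma^{-1}}\,\kappa$, and this map works for $l+1$. The claim follows.

For $l=j$ we obtain from (a) that $(\kappa F')_j-F_j\in\ov M_j(X)$. The function $(\kappa F')_j-F'_j$ is bounded, since it results from substituting $F'_{<j}$ into a bounded function. Hence $\Delta_sF_j+\ov M_j(X)$ contains a bounded function for every $s\geq i$. By Lemma~\ref{AR}(2), so does $F_j+\ov M_j(X)$. By (a), we can make $F_j$ bounded without changing $F_{<j}$. This completes the induction on $j$.

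\medskip
\emph{Step 4. Proof of $(B_i)$.}

Let $X=Y$. By $(A_i)$, the set $\cO(g)$ contains a map $\gamma\pi_i$, where $\gamma$ is a bounded unitriangular polynomial map in $x_i,\ldots,x_n$ over $\cF_{<i}$. We have $\gamma_i=g_i$. Every pair in $R(\pi_i(X_k))$ lifts to a pair in $R(X_k)$, so $\gamma$ and its positive powers map $R(\pi_i(X_k))$ into itself. Let $x\in\Lambda$ and $v\in X_k$, and let $\Phi$ belong to the system of $X_k$. Modulo $p$, the expression
$$\Phi\bigl(\gamma^t\pi_i(x+v)-\gamma^t\pi_i(x)\bigr)$$
is a polynomial in $t$ of bounded degree that vanishes on $\F_p$. So it is the zero polynomial. The vanishing of its coefficient of $t$ shows that $\log\gamma$, preceded by $i-1$ zeros, solves $E_i$ over $\cF$. By~\eqref{sat}, the function $\mu=g_i-x_i$ lies in $\ov M_i(X)$.

Now $\kappa_\mu$ has the same $i$th coordinate as $g$, and it is induced by some $h\in\Gamma_i(X)$. By Step~1, $g\pi_i=\kappa_\mu\pi_ih'=\pi_ihh'$ for some $h'\in\Gamma_{i+1}(X)$.
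\end{proof}

\begin{proof}[Proof of Proposition~\ref{linear}]
Take $X=X^{(1)}$ and $Y=X^{(2)}$. The given permutation $g$ lies in $\iso_1(X,Y)$. By $(A_1)$, there is a polynomial map $\gamma\in W$ of bounded degree that maps $R(\ov X_k)$ into $R(\ov Y_k)$ for every $k$. It maps the first relation onto the second, because $|\ov X_k|=|\ov Y_k|$. Let $A\in W_0$ be the derivative of $\gamma$ at $0$, and let $v\in\ov X_k$. By Lemma~\ref{mult}, the polynomial curve
$$t\mapsto\frac{\gamma(tv)-\gamma(0)}{t}$$
lies in $\ov Y_k$ for all $t\in\F_p^*$. Both the curve and the equations of $\ov Y_k$ have bounded degree, so the curve satisfies these equations identically. At $t=0$ we get $Av\in\ov Y_k$. Thus $A\ov X_k=\ov Y_k$ for all $k$, contrary to the choice of the counterexamples.
\end{proof}

\section{Proof of Theorem~\ref{main}}

Choose $p_0(n)\geq n$ so that Proposition~\ref{linear} holds for $p\geq p_0(n)$ with $m=n^2$ and with $d=d(n)$ from Lemma~\ref{orbits}. Let $p\geq p_0(n)$ and $G=\F_p^n$.

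\begin{lemm}\label{cyc}
Let $H,H'\leq W_0$ and $g\in W$. Suppose that for every $X\in\orb(H,G)$ we have $g(R(X))=R(X^g)$ with $X^g\in\orb(H',G)$. Then there is $A\in W_0$ such that $AX=X^g$ for all $X\in\orb(H,G)$.
\end{lemm}

\begin{proof}
By Lemma~\ref{orbits} and Proposition~\ref{linear}, any $n^2$ or fewer of the sets $\{A\in W_0:AX=X^g\}$ have a common element. A nonempty intersection of such sets is a coset of a subgroup of $W_0$, and $|W_0|=p^{n(n-1)/2}$. Start from $W_0$ and intersect with one of these sets at a time, as long as this makes the intersection smaller. The process stops after at most $\binom n2+1\leq n^2$ steps. So the intersection of all the sets is nonempty.
\end{proof}

The next argument follows the reduction to cyclotomic $S$-rings in \cite{HM} and \cite[Proposition~3.4]{FK}.

\begin{lemm}\label{orbitals}
Let $K\geq T$ be a $2$-closed subgroup of $\sym(G)$. Then the orbitals of $P=K\cap W$ are the relations $R(X)$, where $X$ runs over the orbits of $H=K\cap W_0$.
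\end{lemm}

\begin{proof}
Let $P_1$ be the group of all elements of $W$ that preserve each of these relations. They are the orbitals of $TH$, and hence of $P_1$. Since $K$ is $2$-closed, $P_1\leq P$. Suppose that $P_1\neq P$. As $P$ is a $p$-group, some $g\in P\setminus P_1$ normalizes $P_1$ and so permutes its orbitals. By Lemma~\ref{cyc}, $A^{-1}g\in P_1$ for some $A\in W_0$. Then $A\in P\cap W_0=H\leq P_1$, whence $g\in P_1$, a contradiction.
\end{proof}

Now let $K\geq T$ be $2$-closed, and let $T'\leq K$ be a regular subgroup isomorphic to $G$. By Lemma~\ref{babai}, it suffices to show that $T$ and $T'$ are conjugate in $K$. By Sylow's theorem and Lemma~\ref{sylow}, we may assume that $T'=g^{-1}Tg$ with $g\in W$. The group $gKg^{-1}$ is also $2$-closed and contains $T$, and $g$ maps the orbitals of $K\cap W$ to those of $gKg^{-1}\cap W$. By Lemmas~\ref{orbitals} and~\ref{cyc}, there is $A\in W_0$ such that $k=A^{-1}g$ preserves every orbital of $K\cap W$. Then $k\in K$ and $k^{-1}Tk=T'$. Theorem~\ref{main} is proved.

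We can now answer the question from~\cite{KR}.

\begin{prop}\label{notnec}
For every sufficiently large prime $p$ there is a decomposable $S$-ring $\A$ over $G=C_p^4$, the $S$-wreath product with $S=U/L$, such that $\A$, $\A_U$ and $\A_{G/L}$ are $CI$-$S$-rings but Condition~\eqref{KR} fails.
\end{prop}

\begin{proof}
Let $G=L\oplus\F_{p^2}\oplus\F_p$ with $L=\F_p$, and let $U=L\oplus\F_{p^2}$. Identify $S$ with $\F_{p^2}$, and each of $U$ and $G/L$ with $\F_{p^2}\oplus\F_p$. Over both groups take the cyclotomic $S$-ring defined by the maps $(s,t)\mapsto(as,a^{p+1}t)$, $a\in\F_{p^2}^*$. Both induce over $S$ the $S$-ring with two basic sets. Let $\A$ be their $S$-wreath product. The three $CI$-properties hold by Theorem~\ref{main}, and $\aut_S(\A_S)=\mathrm{GL}_2(p)$.

An automorphism of $\F_{p^2}\oplus\F_p$ that fixes all basic sets preserves both summands and the set $\{(s,s^{p+1}):s\neq0\}$. So it induces on $S$ a similarity of the norm form. The similarities form a group of order $2(p^2-1)<|\mathrm{GL}_2(p)|$, which contains the right-hand side of~\eqref{KR}.
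\end{proof}

\section{Proofs of Theorems~\ref{upper} and~\ref{coprime}}

\subsection{Elementary abelian groups}

Call a matrix $M$ over $\F_p$ \emph{liftable} if it is the reduction of a matrix over $\Z/p^2\Z$ in which every minor that vanishes in $M$ also vanishes. As in \cite{M,Sp,Som}, our examples use maps $(x,w)\mapsto(x,w+F(x))$ and unions of affine subspaces. The new point is that $F$ can be obtained from any nonliftable matrix.

\begin{lemm}\label{nonlift}
If there is a nonliftable $r\times s$ matrix $M$ over $\F_p$ and $p>2r+4s+4$, then $C_p^{r+s+1}$ is not a $CI$-group.
\end{lemm}

\begin{proof}
Let $v_1,\ldots,v_N\in V=\F_p^r$ be the columns of $(I\mid M)$, where $N=r+s$. Choose lifts $\tilde v_i$ of these vectors and lifts $\tilde\xi$ of all nonzero $\xi\in V^*$ to $\Z/p^2\Z$. Whenever $\xi(v_i)=0$, write $\tilde\xi(\tilde v_i)=pa_{\xi i}$ with $a_{\xi i}\in\F_p$.

No choice of lifts makes all $a_{\xi i}$ zero. Indeed, for such a choice the lifts of any $r$ dependent vectors $v_i$ would be annihilated by some $\tilde\xi$, and so would have determinant $0$. If $(B\mid B')$ is the matrix of the $\tilde v_i$, then $B^{-1}B'$ would show that $M$ is liftable. Changing the lifts by $pu_i$ and $p\eta_\xi$ adds $\xi(u_i)+\eta_\xi(v_i)$ to $a_{\xi i}$. So the linear system $a_{\xi i}+\xi(u_i)+\eta_\xi(v_i)=0$ in $u_i\in V$ and $\eta_\xi\in V^*$ is inconsistent. Hence there are $b_{\xi i}\in\F_p$, equal to zero unless $\xi(v_i)=0$, such that
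\begin{equation}\label{stress}
\sum_\xi b_{\xi i}\xi=0\ \text{ for all }i,\qquad\sum_ib_{\xi i}v_i=0\ \text{ for all }\xi,\qquad\sum_ic_i\neq0,
\end{equation}
where $c_i=\sum_\xi b_{\xi i}a_{\xi i}$.

Let $\delta:\Z/p^2\Z\to\F_p$ be the second digit in base $p$, so that $\delta(a+pb)=\delta(a)+b$. For $x\in V$ with a lift $\tilde x$ put
$$F_i(x)=\sum_\xi b_{\xi i}\,\delta(\tilde\xi(\tilde x)).$$
By~\eqref{stress}, this does not depend on the lift, and $F=(F_1,\ldots,F_N)$ takes values in the $s$-dimensional space $V'=\{w\in\F_p^N:\sum_iw_iv_i=0\}$. Also $F_i(x+v_i)-F_i(x)=c_i$.

In $G=V\oplus V'$ define
$$X_i=\{(v_i,w):w_i=0\},\qquad Y_i=\{(v_i,w):w_i=c_i\}\qquad(1\leq i\leq N),$$
and let $X_i=Y_i$, $N<i\leq N+s$, be the singletons of a basis of $V'$. The permutation $f(x,w)=(x,w+F(x))$ maps $R(X_i)$ onto $R(Y_i)$ for all $i$. Suppose that $\beta\in\aut(G)$ maps $X_i$ onto $Y_i$ for all $i$. Then $\beta(x,w)=(x,w+\ell(x))$, where $\ell:V\to V'$ is linear and $\ell(v_i)_i=c_i$. The endomorphism $e_i\mapsto\ell(v_i)$ of $\F_p^N$ has image in $V'$ and vanishes on $V'$. So its trace $\sum_ic_i$ is zero, contrary to~\eqref{stress}. Thus there is no such $\beta$.

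Finally, in $G\oplus\F_p$ let $X$ be the union of the sets $G\times\{1\}$, $\{(0,2)\}$ and $X_i\times\{i+2\}$, $1\leq i\leq N+s$, and of their negatives. Define $Y$ in the same way from the $Y_i$. Then $f\times\mathrm{id}$ maps $R(X)$ onto $R(Y)$. By the assumption on $p$, the listed sets have distinct nonzero last coordinates. So the only affine hyperplanes inside $X$ or $Y$ are $G\times\{\pm1\}$. Suppose that an automorphism $\alpha$ maps $X$ onto $Y$. Replacing $\alpha$ by $-\alpha$ if necessary, we have $\alpha(x,t)=(\beta(x)+tb,t)$ with $\beta\in\aut(G)$ and $b\in G$. It fixes $(0,2)$, so $b=0$. Then $\beta(X_i)=Y_i$ for all $i$, which is impossible.
\end{proof}

The following construction encodes arithmetic by incidences, in the manner of von Staudt.

\begin{lemm}\label{matrix}
If $p<2^{k^3}$, then there is a nonliftable $(7k+6)\times(6k+6)$ matrix over $\F_p$.
\end{lemm}

\begin{proof}
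Put $b=2^k$ and $a_t=\lfloor p/b^{k^2-t}\rfloor$ for $0\leq t\leq k^2$. Then $a_0=0$, $a_{k^2}=p$, and $a_{t+1}-ba_t$ is a sum of distinct numbers among $1,2,\ldots,2^{k-1}$. Define an integer matrix $A$ with rows $0,\ldots,k$ and $6k+4$ columns. Every row begins with the $3k+4$ entries
$$1,\quad\pm2^0,\pm2^1,\ldots,\pm2^k,\quad a_0,a_k,a_{2k},\ldots,a_{k^2}.$$
Row $0$ continues with $k$ triples $(1,b,0)$. Row $i\geq1$ continues with the triples $(a_t,ba_t,-a_{t+1})$ for $(i-1)k\leq t<ik$. Put
$$M=\begin{pmatrix}A&0&\mathbf 1\\ I&\mathbf 1&\mathbf 1\\ \mathbf 1^{T}&1&1\end{pmatrix},$$
where $\mathbf 1$ denotes a column of ones. Suppose that $\ov M$ is liftable, with a lift $\widetilde M$. After scaling rows and columns, the last row and the last column of $\widetilde M$ consist of ones. Call an entry of $M$ \emph{exact} if it agrees modulo $p^2$ with the corresponding entry of $\widetilde M$. We have three rules.

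(a) Entries divisible by $p$ lift to $0$.

(b) Equal entries in one row or one column have equal lifts. This follows from the $2\times2$ minors through the last row or column. In particular, all entries $0$ and $1$ are exact.

(c) If some entries in a row of $A$ have sum $0$, then so do their lifts. Indeed, take their columns and the last but one column, together with their row and the matching rows of $I$. The resulting minor is their sum up to sign.

By (c) and the identities $1+(2^0+\cdots+2^{j-1})-2^j=0$ and $2^j-2^j=0$, the initial entries $\pm2^j$ of every row of $A$ are exact. By (b), so are the entries $b$ of row $0$. Suppose that the first entry of a triple $(a_t,ba_t,-a_{t+1})$ is exact. The minor $\left|\begin{smallmatrix}1&b\\ a_t&ba_t\end{smallmatrix}\right|$ shows that the second is exact, and then (c) shows that the third is. By (c) again, every entry $a_{t+1}$ in the same row is exact. Rule (b) carries the exactness of $a_{ik}$ from row $i$ to the first triple of row $i+1$. Starting from $a_0=0$, we find an exact entry $a_{k^2}=p$. This contradicts (a).
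\end{proof}

To prove Theorem~\ref{upper}, let $k=\lceil(\log_2p)^{1/3}\rceil$, so that $p<2^{k^3}$. By Lemmas~\ref{nonlift} and~\ref{matrix}, the group $C_p^{13k+13}$ is not a $CI$-group if $p>38k+40$. For $k=2$ this inequality holds because $p\geq127$, and for $k\geq3$ it holds because $p>2^{(k-1)^3}$. The theorem follows, since the $CI$-property passes to subgroups.

\subsection{Products of groups of coprime orders}

We now prove Theorem~\ref{coprime}. For $p\in\{2,3\}$ define a space $V$, vectors $v_1,\ldots,v_r\in V$ and a function $F:V\to\F_p$ as follows:
$$\begin{array}{llll}
p=2:&V=\F_2^2,&r=3,&F=x_1x_2;\\[2pt]
p=3:&V=\F_3^4,&r=5,&F=\sum_{i<j<k}x_ix_jx_k.
\end{array}$$
In both cases $v_i=e_i$ for $i<r$ and $v_r=-(e_1+\cdots+e_{r-1})$. Up to a scalar, $\sum_iv_i=0$ is the only linear relation among the $v_i$. Put $m_i(x)=F(x+v_i)-F(x)$. Then
\begin{equation}\label{mi}
m_i(x+v_i)=m_i(x),\qquad m_1(x)+\cdots+m_r(x)=-1.
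\end{equation}
Indeed, for $p=2$ the $m_i$ are $x_2$, $x_1$ and $x_1+x_2+1$. For $p=3$ put $\sigma=\sum_{i<j}x_ix_j$. For $i\leq4$ we have $m_i=\partial F/\partial x_i$, which does not involve $x_i$, and these four functions have sum $2\sigma$. Moreover, for $t\in\F_3$,
$$F(x-tv_5)=F(x)+2t\sigma+3t^2\sum_ix_i+4t^3=F(x)+t(2\sigma+1).$$
So $F$ is affine on every line in the direction $v_5$, and $m_5=-2\sigma-1$. This proves~\eqref{mi}.

Let $Q=\F_{q_1}\oplus\cdots\oplus\F_{q_r}$ and $G=V\oplus\F_p\oplus Q$. Put $B=\{1\}$ for the statement about $DCI$-groups, and $B=\{\pm1\}$ for the two statements about $CI$-groups. By the assumptions on $q_i$, there is $\omega_i\in\F_{q_i}^*$ of order $p$ modulo $B$. For $1\leq i\leq r$ and $c\in\F_p$ put
\begin{align*}
X_i&=\{(v_i,w,y):w\in\F_p,\ y\in Q,\ y_i\in\omega_i^wB\},\\
Z_c&=\{(0,0,y):y_i\in\omega_i^{t_i}B\text{ for some }t_1,\ldots,t_r\in\F_p\text{ with }t_1+\cdots+t_r=c\},\\
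Y_c&=Z_c\cup\bigcup_{i=1}^r\bigcup_{\varepsilon\in B}\varepsilon X_i.
\end{align*}
The sets $Z_c$ are pairwise disjoint, and the elements of $Y_c$ with first coordinate $v_i$ form $X_i$. If $B=\{\pm1\}$, then $Y_c=-Y_c$. Taking exponents in $\{0,\ldots,p-1\}$, define $f\in\sym(G)$ by
$$f(x,w,y)=\bigl(x,\ w+F(x),\ (\omega_1^{m_1(x)}y_1,\ldots,\omega_r^{m_r(x)}y_r)\bigr).$$
By the first equality in~\eqref{mi}, $f$ preserves every $R(X_i)$. By the second, it maps $R(Z_0)$ onto $R(Z_{-1})$. Hence $\cay(G,Y_0)\cong\cay(G,Y_{-1})$.

Suppose that $\alpha(Y_0)=Y_{-1}$ for some $\alpha\in\aut(G)$. By coprimality, $\alpha=\beta\times\gamma$ with $\beta\in\aut(V\oplus\F_p)$ and $\gamma\in\aut(Q)$. The map $\beta$ preserves the set $\{\pm v_1,\ldots,\pm v_r\}\times\F_p$. The size of this set is not divisible by $p^2$, so its stabilizer under translations is exactly $0\oplus\F_p$. Hence $\beta$ induces an automorphism of $V$ taking $v_i$ to $\pm v_{\tau(i)}$ for some permutation $\tau$. The signs are equal, by the uniqueness of the relation among the $v_i$. Replacing $\alpha$ by $-\alpha$ if necessary when $p=3$, we may assume that
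$$\beta(v_i,0)=(v_{\tau(i)},t_i),\qquad 1\leq i\leq r.$$
Here $\sum_it_i=0$ because $\sum_iv_i=0$.

Let $y=(1,\ldots,1)\in Q$. Since $(v_i,0,y)\in X_i$, we have $\gamma(y)_{\tau(i)}\in\omega_{\tau(i)}^{t_i}B$ for all $i$. So $\alpha(0,0,y)\in Z_0$. But $(0,0,y)\in Y_0$, whereas $Z_0$ is disjoint from $Y_{-1}$. This contradiction proves Theorem~\ref{coprime}.

\begin{thebibliography}{99}

\bibitem{B} L.~Babai, \emph{Isomorphism problem for a class of point-symmetric structures}, Acta Math. Acad. Sci. Hungar. \textbf{29} (1977), 329--336.

\bibitem{C} J.~W.~S.~Cassels, \emph{An embedding theorem for fields}, Bull. Austral. Math. Soc. \textbf{14} (1976), 193--198.

\bibitem{CL} M.~Conder, C.~H.~Li, \emph{On isomorphisms of finite Cayley graphs}, European J. Combin. \textbf{19} (1998), 911--919.

\bibitem{D} T.~Dobson, \emph{On the isomorphism problem for Cayley graphs of abelian groups whose Sylow subgroups are elementary abelian or cyclic}, Electron. J. Combin. \textbf{25} (2018), P2.49.

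\bibitem{E} D.~Eisenbud, \emph{Commutative algebra with a view toward algebraic geometry}, Springer, New York, 1995.

\bibitem{EP} S.~Evdokimov, I.~Ponomarenko, \emph{Schurity of $S$-rings over a cyclic group and generalized wreath product of permutation groups}, St. Petersburg Math. J. \textbf{24} (2013), 431--460.

\bibitem{FK} Y.-Q.~Feng, I.~Kov\'acs, \emph{Elementary abelian groups of rank $5$ are DCI-groups}, J. Combin. Theory Ser. A \textbf{157} (2018), 162--204.

\bibitem{HM} M.~Hirasaka, M.~Muzychuk, \emph{An elementary abelian group of rank $4$ is a CI-group}, J. Combin. Theory Ser. A \textbf{94} (2001), 339--362.

\bibitem{KM} I.~Kov\'acs, M.~Muzychuk, \emph{The group $\Z_p^2\times\Z_q$ is a CI-group}, Comm. Algebra \textbf{37} (2009), 3500--3515.

\bibitem{KMPRS} I.~Kov\'acs, M.~Muzychuk, P.~P.~P\'alfy, G.~Ryabov, G.~Somlai, \emph{CI-property of $C_p^2\times C_n$ and $C_p^2\times C_q^2$ for digraphs}, arXiv:2201.02725.

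\bibitem{KR} I.~Kov\'acs, G.~Ryabov, \emph{CI-property for decomposable Schur rings over an abelian group}, Algebra Colloq. \textbf{26} (2019), 147--160.

\bibitem{KR2} I.~Kov\'acs, G.~Ryabov, \emph{The group $C_p^4\times C_q$ is a DCI-group}, arXiv:1912.08835.

\bibitem{M} M.~Muzychuk, \emph{An elementary abelian group of large rank is not a CI-group}, Discrete Math. \textbf{264} (2003), 167--185.

\bibitem{Now} L.~A.~Nowitz, \emph{A non-Cayley-invariant Cayley graph of the elementary abelian group of order $64$}, Discrete Math. \textbf{110} (1992), 223--228.

\bibitem{P} P.~P.~P\'alfy, \emph{On the isomorphism problem of Cayley digraphs}, arXiv:2610.33692.

\bibitem{R} G.~Ryabov, \emph{The Cayley isomorphism property for the group $C_4\times C_p^2$}, arXiv:2003.08118.

\bibitem{Som} G.~Somlai, \emph{Elementary abelian $p$-groups of rank $2p+3$ are not CI-groups}, J. Algebraic Combin. \textbf{34} (2011), 323--335.

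\bibitem{Sp} P.~Spiga, \emph{Elementary abelian $p$-groups of rank greater than or equal to $4p-2$ are not CI-groups}, J. Algebraic Combin. \textbf{26} (2007), 343--355.

\bibitem{Wi} H.~Wielandt, \emph{Finite permutation groups}, Academic Press, New York, 1964.

\bibitem{WQYG} T.~Wu, L.~Qin, Y.~Yu, X.~Gao, \emph{A Sylow reduction for isomorphisms of Cayley graphs on abelian groups of cube-free order}, arXiv:2611.32366.

\end{thebibliography}

\end{document}
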